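\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ve}{\varepsilon}

\title{Uniqueness of Cylindrical Tangent Cones with a Resonant Hardt--Simon Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $C\times\bR$ is unique as a multiplicity one tangent cone of a stationary hypersurface whenever $C$ is strictly minimizing and its sign-changing Jacobi fields satisfy the usual rigidity condition. Nothing is assumed about the degree of the positive Jacobi field or about the higher asymptotics of the Hardt--Simon leaves, which answers a question of Sz\'ekelyhidi for these cones. We also prove uniqueness for the stable, non-minimizing cylinders $C(\bS^1\times\bS^5)\times\bR^k$, for every $k$. Both results hold in smooth Riemannian manifolds and at infinity in Euclidean space.
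\end{abstract}

\maketitle

\section{Introduction}

The rescalings of a minimal hypersurface at a singular point converge to cones along subsequences, and it is a basic problem to decide whether all subsequences give the same cone. By the theorems of Allard--Almgren \cite{AA} and Simon \cite{Si83}, they do if one limit has multiplicity one and an isolated singularity. The next case is that of a cylinder $C\times\bR^k$, where $C\subset\bR^{n+1}$ is a non-flat minimal hypercone that is smooth away from the origin.

Simon \cite{Si94} and Sz\'ekelyhidi \cite[Theorem 1.2]{Sz} proved uniqueness for such cylinders when $C$ is strictly stable and strictly minimizing, under two conditions on its Jacobi fields. The first is a rigidity condition:
\begin{enumerate}
\item[(R)] Every homogeneous Jacobi field on $C$ that changes sign and has integer degree in $[1-\frac n2,1]$ is generated by a rigid motion.
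\end{enumerate}
The second is that the degree $\gamma$ of the positive Jacobi field, which describes the Hardt--Simon foliation, is not an integer. When $\gamma\in\bZ$ we call $C$ \emph{resonant}. In that case the cylinder has degree one Jacobi fields that do not come from rotations.

The resonant quadratic cones $C_{p,q}=C(\bS^p\times\bS^q)$ are $C_{3,3}$, $C_{2,4}$ and $C_{1,5}$. Uniqueness was proved for $C_{3,3}\times\bR$ by Sz\'ekelyhidi \cite{Sz}, and for $C_{2,4}\times\bR$ by Firester--Tsiamis--Wang \cite{FTW}. Huang--Zhao \cite{HZ} extended both results to all $k$ and to stationary varifolds of any codimension in Euclidean space; see also \cite{U} for $C_{3,3}\times\bR^k$. The proofs in \cite{Sz,FTW,HZ} depend on an inequality $b_++b_-\neq0$ for the second coefficients in the expansions of the two Hardt--Simon leaves. This shows that the extra Jacobi fields are obstructed at a definite order. For a general resonant cone the obstruction might vanish to infinite order, and Sz\'ekelyhidi \cite[Remark 3.2]{Sz} asked whether uniqueness would then still hold. The recent theorem of Fang--Han \cite{FH} on cylindrical tangent flows also excludes resonance. Our first theorem shows that no information about the obstruction is needed.

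\begin{theorem}\label{thm:main}
Let $C\subset\bR^{n+1}$ be a strictly minimizing hypercone with an isolated singularity that satisfies {\rm(R)}. Let $M$ be a stationary integral varifold of codimension one in a smooth Riemannian $(n+2)$-manifold. If $C\times\bR$ is a multiplicity one tangent cone of $M$ at a point, then it is the only tangent cone there. If $M$ is stationary in all of Euclidean $\bR^{n+2}$, the same holds for tangent cones at infinity.
\end{theorem}

Strict stability is not assumed. Our second theorem treats the remaining resonant quadratic cone, which is stable but not area-minimizing \cite{Simoes}.

\begin{theorem}\label{thm:15}
For every $k\geq1$, the conclusions of Theorem \ref{thm:main} hold for $C_{1,5}\times\bR^k$ in ambient dimension $8+k$. Away from the singular axis, the rescalings converge at a power rate.
\end{theorem}

Together with \cite{Si94,Sz,FTW,HZ}, this settles $C_{p,q}\times\bR^k$ for hypersurfaces of Euclidean space, for every stable $C_{p,q}$ and every $k$. For $k=1$ we obtain the following list.

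\begin{corollary}\label{cor}
The conclusions of Theorem \ref{thm:main} hold for $C=C_{p,q}$ with $p+q\geq6$, and for Cartan's isoparametric cubic cones in $\bR^{14}$ and $\bR^{26}$.
\end{corollary}

The cubic cone in $\bR^{14}$ is resonant, with $\gamma=-3$. To our knowledge it is not covered by any earlier result. One would like to have uniqueness of $C\times\bR^k$ for every minimizing $C$ and every $k$, and we do not prove this. Strict minimality, condition (R) and $k=1$ are all used in Theorem \ref{thm:main}.

The proofs use no gluing and no \L{}ojasiewicz inequality near the cylinder. As in \cite{SS,Sz}, we measure the distance to the cylinder by trapping $M$ between Hardt--Simon leaves. If this distance does not decay at a power rate, then $M$ is smooth in a punctured ball. We then blow up a second time, now linearizing the velocity $X\cdot\nu$ of the rescalings. This velocity may be much smaller than any power of the distance, and Proposition \ref{prop:linear} shows that it still cannot concentrate on the axis. A balancing identity removes the rotations from its limit, which leaves a single direction. The distance is therefore eventually monotone, and the velocity is integrable. The principle that one neutral direction forces convergence is familiar from gradient-like systems \cite{HR}. For $C_{1,5}$ the mechanism is different. The resonant fields are odd along the axis, so they would push $M$ into the non-minimizing side somewhere, and explicit barriers rule this out.

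\section{Main Results}

We write $X=(x,y)\in\bR^{n+1}\times\bR^k$, $r=|x|$ and $\rho=|X|$. Let $\bC=C\times\bR^k$, with Jacobi operator $\cL$ and axis $\{r=0\}$. The components of $\bR^{n+1}\setminus C$ are $U_\pm$, and the normal $\nu$ of $C$ points into $U_+$. All varifolds are integral and of codimension one, and in set notation we identify them with their supports. The positive constants $K,c$ may change from line to line.

For a $C^2$ function $\Xi$ with $\nabla\Xi\neq0$, put
\[
\cH(\Xi)=|\nabla\Xi|\operatorname{div}\bigl(\nabla\Xi/|\nabla\Xi|\bigr).
\]
We use three maximum principles for a stationary varifold $M$.
\begin{enumerate}
\item[(M1)] If $\Xi|_M$ has a local maximum, then $\cH(\Xi)\leq0$ there, where $\cH$ is computed in the ambient metric \cite{SW}.
\item[(M2)] If $M$ touches a connected smooth minimal hypersurface from one side, then $M$ contains it \cite{SW}.
\item[(M3)] In Euclidean space, if $M\cap\bC$ is contained in the axis, then it is empty \cite{Il}.
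\end{enumerate}

Let $\Sigma$ be the link of $C$. Let $\psi_1>0,\psi_2,\dots$ be orthonormal eigenfunctions of $-\Delta_\Sigma-|A_\Sigma|^2$, with eigenvalues $\mu_1<\mu_2\leq\cdots$. Our cones are stable, so we may set
\[
s_j=\sqrt{\mu_j+\tfrac14(n-2)^2},\qquad \gamma_j=1-\tfrac n2+s_j,\qquad \gamma=\gamma_1,\qquad m=1-\gamma .
\]
The functions $r^{\gamma_j}\psi_j$ are Jacobi fields. Since $\mu_1\leq1-n$ by \cite{Simons}, we have $\gamma<-1$. On a stable quadratic cone, the only degrees $\gamma_j\leq1$ with $j\geq2$ are $0$ and $1$, and they come from translations and rotations \cite{SS}. So these cones satisfy (R).

A \emph{rotation field} is a function $z=ZX\cdot\nu$ on $\bC$ with $Z$ skew-symmetric. It is orthogonal to $\psi_1$ on each slice $r\Sigma\times\{y\}$. The rotations of $\bC$ form a compact manifold $\cO$, whose tangent space at $\bC$ consists of the rotation fields. By analyticity, elements of $\cO$ and rotation fields are determined by their restrictions to
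\[
\Omega=\bC\cap\{\tfrac18\leq r\leq\tfrac14,\ |y|\leq\tfrac14\}.
\]
Hence an element of $\cO$ that is $t$-close to $\bC$ over $\Omega$ is the image of $\bC$ under a rotation $I+O(t)$. If stationary varifolds $M_i$ converge to $\bC$, then by Allard's theorem \cite{Al} they are graphs of functions $u_i$ over compact sets off the axis. If $u_i/t_i\to u$ with $t_i\to0$, then rotating $M_i$ by $\exp(t_iZ)$ replaces $u$ by $u+z$.

The following lemma is a version of the separation of variables in \cite[Appendix 1]{Si94}.

\begin{lemma}\label{lem:jacobi}
Assume {\rm(R)}. There is $\ve\in(0,1)$ with the following property. If $\cL u=0$ off the axis and
\begin{equation}\label{eq:growth}
|u|\leq Kr^\gamma(\rho^{m+\ve}+\rho^{m-\ve}),
\end{equation}
then $u=z+r^\gamma\psi_1P$. Here $z$ is a rotation field, and $P$ is a polynomial in $(r^2,y)$ that is homogeneous of degree $m$ in $(r,y)$. The polynomial $P$ is determined by $P(0,\cdot)$, and it vanishes if $m\notin\bZ$.
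\end{lemma}

\begin{proof}
The function $U_j(r,y)=r^{-\gamma_j}\int_\Sigma u\psi_j$ solves
\begin{equation}\label{eq:weighted}
\operatorname{div}(r^{1+2s_j}\nabla U_j)=0\qquad\text{in }(0,\infty)\times\bR^k,
\end{equation}
and it is $O(r^{s_1-s_j})$ on each annulus. We may test \eqref{eq:weighted} against smooth functions of $(r^2,y)$ supported in an annulus. Indeed, cutting off at $r\sim\tau$ produces an error $O(\tau^{s_1+s_j})$, and if $s_j=0$ a logarithmic cutoff produces an error $O(|\log\tau|^{-1})$.

As for spherical harmonics, every polynomial in $(r^2,y)$ is a sum of powers of $\rho^2$ times homogeneous polynomial solutions of \eqref{eq:weighted}. These solutions therefore span a dense set of continuous functions on the unit half-sphere. Each is determined by its values at $r=0$. If $Q$ is one of them, of degree $l$, then the integral $\int U_j(\rho\,\cdot)\,Q\,r^{1+2s_j}$ over the half-sphere is a combination of $\rho^l$ and $\rho^{-l-k-2s_j}$. By \eqref{eq:growth}, it is at most $K\rho^{1-\gamma_j}(\rho^\ve+\rho^{-\ve})$ in absolute value.

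Choose $\ve$ smaller than every non-zero number $|l+\gamma_j-1|$. Then the second power never occurs, and the first occurs only if $l+\gamma_j=1$. By (R), the resulting terms with $j\geq2$ are rotation fields.
\end{proof}

We fix this $\ve$. The next lemma gives an alternative in the spirit of Merle--Zaag \cite{MZ}, and we will apply it to two different sequences.

\begin{lemma}\label{lem:sequence}
Let $(x_j)_{j\geq j_0}$ be bounded and non-negative. Call $j$ \emph{dominant} if $x_j>0$ and $x_l\leq2^{\ve|l-j|}x_j$ for all $l$, and let $I$ be the set of dominant indices.
\begin{enumerate}[\rm(a)]
\item If $I$ is finite, then $x_j\leq K2^{-\ve j}$.
\item Suppose that $I$ is infinite and that, for some $c>0$, we have $\liminf_{I\ni j\to\infty}x_{j+l}/x_j>c$ for every $l\in\bZ$. Then $x_l\leq K2^{\ve|l-j|}x_j$ for all $l$ and all large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $x\not\equiv0$. For each $l$, an index that maximizes $2^{-\ve|l-j|}x_j$ is dominant. Hence $x_l\leq\max_{j\in I}2^{-\ve|l-j|}x_j$, which proves (a). If $j<j'$ are consecutive elements of $I$, it also gives
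\[
x_l\leq\max\{2^{-\ve(l-j)}x_j,\ 2^{-\ve(j'-l)}x_{j'}\}\qquad\text{for }j\leq l\leq j'.
\]
Choose $L$ with $2^{-\ve L}<c$. If $j$ is large and $j'-j\geq2L$, then $l=j+L$ yields $x_{j'}>x_j$, while $l=j'-L$ yields $x_j>x_{j'}$. So $I$ has bounded gaps. Every large $j$ thus lies at bounded distance from some $j^*\in I$, and $x_j\geq cx_{j^*}$. This proves (b).
\end{proof}

Until the end of the proof of Theorem \ref{thm:main}, let $k=1$ and let $C$ be as in that theorem. If $m\in\bZ$, let $P$ be the polynomial of Lemma \ref{lem:jacobi} with $P(0,y)=y^m$. Otherwise let $P=0$. Put
\[
\phi=r^\gamma\psi_1P,\qquad
h(r)=\begin{cases}r^\gamma,& s_1>0,\\ r^\gamma\max\{1,\log r\},&s_1=0,\end{cases}
\qquad t(\lambda)=\lambda h(1/\lambda).
\]
The function $h$ is decreasing, and so is $rh(r)$ for large $r$.

By Hardt--Simon \cite[Theorems 2.1 and 3.2]{HS}, $U_\pm$ is foliated by the dilations of a smooth minimal hypersurface $S_\pm$, unique up to scaling, on which $x\cdot\nu\neq0$. Strict minimality allows us to scale it so that its end is the graph of $\pm(1+o(1))h\psi_1$ over $C$. By elliptic estimates, the positive Jacobi field $|x\cdot\nu|$ on $S_\pm$ is comparable to $h$.

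Define $\Phi=\pm\lambda^m$ on $\lambda S_\pm$ and $\Phi=0$ on $C$. Then $\Phi$ is continuous and homogeneous of degree $m$, and $|\Phi|$ is invariant under the symmetries of $C$. For each $p\in\bR$,
\begin{equation}\label{eq:leaves}
\begin{aligned}
\{\Phi=p\}&\ \text{ is the graph of }\ (p+o(1))\,h\psi_1&&\text{as }r\to\infty,\\
\{\Phi=p\lambda^m\}&\ \text{ is the graph of }\ t(\lambda)\,(p\,r^\gamma\psi_1+o(1))&&\text{as }\lambda\to0,
\end{aligned}
\end{equation}
the second locally uniformly in $r>0$. A point $x$ with $|\Phi(x)|\leq1$ has distance at least $c\,h(1+|x|)$ from $\{|\Phi|\geq2\}$. Rescaling and iterating this, we find that on bounded sets, as $\lambda\to0$,
\begin{equation}\label{eq:move}
\Phi(x)=O(\lambda^m)\ \text{ and }\ |x'-x|=O(t(\lambda))\quad\Longrightarrow\quad\Phi(x')=O(\lambda^m).
\end{equation}

The next lemma carries information from unit scale down to the scale of a leaf. Given $\lambda_i\to0$ and a large constant $R$, we write
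\[
t_i=t(\lambda_i),\qquad N_i=\bC\cap\{R\leq r\leq(8\lambda_i)^{-1},\ |y|\leq(8\lambda_i)^{-1}\}.
\]

\begin{lemma}\label{lem:neck}
Let $v_i$ be functions on $N_i$ with
\begin{equation}\label{eq:neck}
|v_i|\leq Kh,\qquad|\cL v_i|\leq K(r^{-3}h+t_ir^{-1}).
\end{equation}
Suppose that $t_i^{-1}\lambda_iv_i(X/\lambda_i)\to r^\gamma\psi_1U$ locally uniformly off the axis, and that $U(X)\to p$ as $X\to0$. Then, along any sequence $X_i\in N_i$ with $\lambda_iX_i\to0$,
\[
\Bigl|\frac{v_i}{h\psi_1}-p\Bigr|\leq K(\log r)^{-1/2}+o(1).
\]
\end{lemma}

\begin{proof}
Since $h\psi_1$ is a Jacobi field on $N_i$, the operator $\cP f=(h\psi_1)^{-1}\cL(h\psi_1f)$ has no zeroth order term. On functions of $(r,y)$ it equals $\partial_r^2+\kappa r^{-1}\partial_r+\partial_y^2$, where $\kappa=1+2s_1$ if $s_1>0$ and $\kappa=1+2/\log r$ if $s_1=0$. After enlarging $R$, we have $\kappa\geq1+2/\log r$ in both cases. Therefore
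\[
\cP(\log r)^{-1/2}\leq-\tfrac14r^{-2}(\log r)^{-5/2},\qquad\cP(y^2-r^2)\leq-2.
\]
On $N_i$ we have $rh(r)\geq t_i\lambda_i^{-2}$. So $f_i=v_i/(h\psi_1)-p$ is bounded and satisfies $|\cP f_i|\leq K(r^{-3}+\lambda_i^2)$.

Given $\eta\in(0,1)$, choose $\sigma<\frac18$ such that $|U-p|<\eta$ for $r,|y|\leq\sigma$. For a large $\Lambda$, independent of $\eta$ and $i$, set
\[
W_i=2\eta+\Lambda(\log r)^{-1/2}+\Lambda\sigma^{-2}\lambda_i^2(y^2-r^2)
\]
on the part of $N_i$ where $\lambda_ir\leq\sigma\sqrt{\eta/\Lambda}$ and $\lambda_i|y|\leq\sigma$. Then $\cP W_i\leq-|\cP f_i|$. On the inner, lateral and outer boundaries, $W_i$ is at least $\Lambda(\log R)^{-1/2}$, $\Lambda$ and $\eta$, respectively. Hence $W_i\geq|f_i|$ on the boundary for large $i$, and by the maximum principle also in the interior. Evaluating at $X_i$, we let $i\to\infty$ and then $\eta\to0$.
\end{proof}

Following \cite{Sz}, we define the distance from $M$ to $\cO$ by
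\[
\delta(M)=\min_{q\in SO(n+2)}\ \sup_{(qM)\cap B_1}|\Phi|.
\]
If $q$ attains the minimum, we call $q^{-1}\bC$ an \emph{optimal cone} for $M$. Let $M_i\to\bC$ be stationary for metrics $g_i$ on balls that exhaust the space. We call the sequence \emph{tempered} if $\delta_i=\delta(M_i)>0$ and, for some $K$,
\begin{equation}\label{eq:tempered}
g_i-g_{\rm Euc}=o(\delta_i)\ \text{ in }C^\infty_{\rm loc},\qquad
\limsup_{i\to\infty}\frac{\delta(2^lM_i)}{\delta_i}\leq K2^{\ve|l|}\ \text{ for all }l\in\bZ.
\end{equation}
For the Simons cone in Euclidean space, statements like the following one are proved with nonlinear barriers in \cite[\S5]{Sz} and \cite[Proposition 2.7]{HZ}.

\begin{proposition}\label{prop:blowup}
Let $M_i$ be tempered and put $\lambda_i=\delta_i^{1/m}$. Then $m\in\bZ$. After passing to a subsequence and rotating the $M_i$, the following hold, with $c>0$ depending only on $C$.
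\begin{enumerate}[\rm(i)]
\item $u_i/t_i\to\alpha\phi$ smoothly off the axis, where $|\alpha|\geq c$. For each $l$, the optimal cones for $2^lM_i$ are within $O(t_i)$ of $\bC$.
\item If $y_i\to y_0$, then $\tilde M_i=\lambda_i^{-1}(M_i-(0,y_i))$ converges with multiplicity one to $\{\Phi=\alpha y_0^m\}\times\bR$. For $R$ large, $\tilde M_i$ is a graph over $N_i$, of size $O(h)$ in all scale-invariant norms.
\item $\liminf_i\delta(2^lM_i)/\delta_i>c$ for every $l\in\bZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
Rotate so that $\bC$ is optimal for $M_i$. Comparing over $\Omega$, we see that optimal cones for $2^lM_i$ and $2^{l+1}M_i$ differ by $O(t_i)$. So for each $l$ they are within $O(t_i)$ of $\bC$, and \eqref{eq:move} gives
\begin{equation}\label{eq:trap}
\Phi=O(\delta_i)\quad\text{on bounded subsets of }M_i.
\end{equation}
By \eqref{eq:leaves}, a subsequence of $u_i/t_i$ converges to a Jacobi field $u$. By \eqref{eq:tempered}, there are rotation fields $z_l$, with $z_0=0$, such that $|u-z_l|\leq K2^{\ve|l|-ml}r^\gamma$ in $B_{2^{-l}}$. It follows that $|z_{l+1}-z_l|\leq K2^{\ve|l|}\rho$, and hence $|z_l|\leq K2^{\ve|l|}\rho$. Thus \eqref{eq:growth} holds. By Lemma \ref{lem:jacobi}, a further rotation of size $O(t_i)$ makes $u=\alpha\phi$. This preserves \eqref{eq:trap}.

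Let $y_i\to y_0$ and put $p=\alpha P(0,y_0)$. By \eqref{eq:trap}, $\tilde M_i$ lies between two fixed leaves in $B_{1/\lambda_i}$, and its mass ratios are bounded by monotonicity. Take $R$ large. By compactness and the constancy theorem, near each point of $N_i$ and at scale $r$, $\tilde M_i$ is close to an integer multiple of $\bC$. The integer is locally constant, and it equals one where $r\sim\lambda_i^{-1}$. Allard's theorem and Schauder estimates now show that $\tilde M_i$ is the graph over $N_i$ of a function $v_i$ with $r^l|\nabla^lv_i|\leq K_lh$. Here we used that the metric error is $o(t_i)$ and that $t_i\leq h/r$ on $N_i$. The minimal surface equation gives $|\cL v_i|\leq K(r^{-3}h^2+t_ir^{-1})$, so Lemma \ref{lem:neck} applies.

Let $\tilde M$ be a subsequential limit of $\tilde M_i$. By Lemma \ref{lem:neck} and \eqref{eq:leaves}, $\Phi\to p$ on $\tilde M$ as $r\to\infty$, uniformly in $y$. Suppose that $p'=\sup_{\tilde M}\Phi>p$. After translating in $y$ and taking another limit, the supremum is attained. By (M2), together with (M3) if $p'=0$, this limit contains $\{\Phi=p'\}\times\bR$. That contradicts its behavior as $r\to\infty$. The infimum is treated in the same way. So $\tilde M=\{\Phi=p\}\times\bR$, with multiplicity one by the constancy theorem.

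We claim that $\delta_i^{-1}\Phi(X_i)\to\alpha P(X_0)$ whenever $X_i\in M_i$ converge to $X_0$. If $r(X_0)>0$, this follows from \eqref{eq:leaves}. If $r(X_i)=O(\lambda_i)$, it follows from the previous paragraph. If $r(X_i)\to0$ and $r(X_i)/\lambda_i\to\infty$, it follows from Lemma \ref{lem:neck} and \eqref{eq:leaves}. The definition of $\delta_i$ now gives
\[
1\leq|\alpha|\sup_{B_1}|P|.
\]
Hence $P\neq0$, so $m\in\bZ$, and (i) and (ii) are proved.

Finally, the graph function of $2^lM_i$ over its optimal cone, divided by $t_i$, subconverges to $\alpha\phi+z$ for some rotation field $z$. By orthogonality, this limit has norm at least $|\alpha|\|\phi\|$ in $L^2(\Omega)$. Together with \eqref{eq:leaves}, this proves (iii).
\end{proof}

The leaf in (ii) is smooth when $y_0\neq0$. So on each fixed annulus about the origin and for large $i$,
\begin{equation}\label{eq:smooth}
M_i\text{ is smooth with multiplicity one},\qquad r\geq c\lambda_i,\qquad|A_{M_i}|\leq K/r.
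\end{equation}
We can therefore study Jacobi fields on $M_i$ itself. The next statement is linear, so it applies to fields of any size relative to $\delta_i$. Put $\omega_i=h(r/\lambda_i)/h(1/\lambda_i)$. Then $1\leq\omega_i\leq r^\gamma$ for $r\leq1$, and $\omega_i\to r^\gamma$ off the axis.

\begin{proposition}\label{prop:linear}
In the setting of Proposition \ref{prop:blowup}, let $\cL_i$ be the Jacobi operator of $M_i$ in the metric $g_i$. Let $f_i$ be functions on $M_i\cap\{\frac14<\rho<2\}$ with $|f_i|\leq K\omega_i$ and $|\cL_if_i|\leq K/r$. If $f_i\to0$ locally uniformly off the axis, then $f_i/\omega_i\to0$ uniformly on $M_i\cap\{\frac12\leq\rho\leq1\}$.
\end{proposition}

\begin{proof}
It suffices to consider points $(x_i,y_i)$ with $x_i\to0$ and $y_i\to y_0$, where $\frac12\leq|y_0|\leq1$. On $\tilde M_i$ put
\[
v_i(X)=h(1/\lambda_i)\,f_i\bigl((0,y_i)+\lambda_iX\bigr).
\]
Then $|v_i|\leq Kh$, and the Jacobi operator of $\tilde M_i$ applied to $v_i$ is $O(t_i/r)$. Over $N_i$, this operator differs from $\cL$ by coefficients of scale-invariant size $O(h/r)$. By interior estimates, the pullback of $v_i$ to $N_i$ satisfies \eqref{eq:neck}, provided $\cL_if_i$ obeys the same bound in the scale-invariant $C^1$ norm. Without that proviso, we apply the proof of Lemma \ref{lem:neck} to the operator of $\tilde M_i$ in place of $\cL$. The difference of the two operators, applied to $h\psi_1$ and to $h\psi_1W_i$, is $O(r^{-3}h)$ and $O(\Lambda r^{-3}h)$, and this is absorbed once $R$ is large. So the conclusion of Lemma \ref{lem:neck} holds with $p=0$. This proves the assertion if $|x_i|/\lambda_i\to\infty$.

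Otherwise, $v_i$ subconverges to a Jacobi field $v$ on the smooth hypersurface $\{\Phi=\alpha y_0^m\}\times\bR$. The quotient $v/|x\cdot\nu|$ is bounded and solves an equation with no zeroth order term. It tends to zero as $r\to\infty$, uniformly in $y$. A non-zero supremum or infimum would be attained by a limit of translates in $y$, contrary to the strong maximum principle. Hence $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
At a point, we use normal coordinates and put $M_\tau=2^\tau M$. This is stationary for a metric $g_\tau=g_{\rm Euc}+O(4^{-\tau})$. At infinity, we put $M_\tau=2^{-\tau}M$ and $g_\tau=g_{\rm Euc}$. The set $\cT$ of tangent cones is the limit set of $M_\tau$ as $\tau\to\infty$, so it is compact and connected.

\emph{Step 1: every tangent cone lies in $\cO$.} Otherwise, by connectedness, there are $T_i\in\cT\setminus\cO$ that converge to an element of $\cO$. We have $\delta(T_i)>0$ by the constancy theorem, and $2^lT_i=T_i$. So after a rotation the sequence is tempered. By \eqref{eq:smooth}, $T_i$ has multiplicity one and is smooth away from the origin for large $i$. Such a tangent cone is unique by Simon's theorem (\cite{Si83} at a point, \cite{Si85} at infinity). This contradicts $\bC\in\cT$.

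\emph{Step 2: the distance.} By Step 1, $\delta_j=\delta(M_j)\to0$. We apply Lemma \ref{lem:sequence} to this sequence. In case (a), the optimal cones for $M_j$ and $M_{j+1}$ differ by exponentially small amounts. They therefore converge, and we are done.

Suppose instead that there are infinitely many dominant indices. They satisfy $\delta_j\geq c2^{-\ve j}$, so after rotations they give a tempered sequence. By Proposition \ref{prop:blowup}(iii) and Lemma \ref{lem:sequence}(b), \emph{every} sequence $M_{j_i}$ with $j_i\to\infty$ is then tempered after rotations. In particular, \eqref{eq:smooth} holds for all large $j$.

\emph{Step 3: the velocity.} Let $w_j=g_j(X,\nu)$, where $\nu$ is the $g_j$-unit normal of $M_j$. The Lie derivative of $g_j$ along $X$ is $2g_j+O(4^{-j})$. So \eqref{eq:smooth} gives $|\cL_jw_j|\leq K4^{-j}/r$ on each annulus. Put
\[
D_j=\sup_{M_j\cap\{1/2\leq\rho\leq1\}}|w_j|/\omega_j,
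\]
where in $\omega_j$ we take $\lambda_j=\delta_j^{1/m}$ and measure $r$ from the axis of an optimal cone. This is a bounded sequence. Suppose that $j_i\to\infty$, that $D_{j_i}>0$, and that
\begin{equation}\label{eq:D}
D_l\leq K2^{\ve|l-j_i|}D_{j_i}\quad\text{for all }l.
\end{equation}
We claim that along a subsequence, rotated as in Proposition \ref{prop:blowup},
\begin{equation}\label{eq:velocity}
f_i:=w_{j_i}/D_{j_i}\longrightarrow\beta\phi\quad\text{off the axis, with }\beta\neq0.
\end{equation}

For fixed $l$, the numbers $\lambda_{j_i+l}$ and $\lambda_{j_i}$ are comparable, and the corresponding axes differ by $O(t(\lambda_{j_i}))=o(\lambda_{j_i})$. So \eqref{eq:D} gives $|f_i|\leq K\omega_{j_i}$ on each annulus. It also gives $4^{-j_i}=o(D_{j_i})$. Thus $f_i$ subconverges to a Jacobi field $f$. Rescaling \eqref{eq:D} shows that $f$ satisfies \eqref{eq:growth}, so $f=\beta\phi+z$ with $z=ZX\cdot\nu$.

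Let $\chi(\rho)$ be a non-increasing cutoff that equals $1$ for $\rho\leq\frac12$ and $0$ for $\rho\geq1$. The first variation formula for the vector field $\chi(\rho)ZX$ reads, in Euclidean terms,
\[
\int_{M_j}\frac{\chi'(\rho)}{\rho}\,(X\cdot\nu)\,(ZX\cdot\nu)=O(4^{-j}).
\]
We have $X\cdot\nu=(1+o(1))w_j$ and $|f_i|\leq Kr^\gamma$. Also, $M_j\cap B_1\cap\{r<\sigma\}$ has mass $O(\sigma^n)$. We may therefore divide by $D_{j_i}$ and pass to the limit. Since $\phi$ is orthogonal to $z$, we get $\int_\bC\rho^{-1}\chi'z^2=0$, so $z=0$. If $\beta$ were zero, Proposition \ref{prop:linear} would contradict the definition of $D_{j_i}$. This proves \eqref{eq:velocity}.

The claim applies to every sequence satisfying \eqref{eq:D} with a given $K$. So the $L^2$ norm of $w_j/D_j$ over $\Omega$ stays away from zero along such indices, and $|\beta|\geq c$. By the homogeneity of $\phi$, we then have $\liminf D_{j_i+l}/D_{j_i}>c$ for every $l$. Lemma \ref{lem:sequence} now shows that either $D_j$ decays exponentially, or \eqref{eq:D} holds along the whole sequence of integers.

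\emph{Step 4: $\sum D_j<\infty$.} Only the second alternative needs an argument. For large $\tau$ and $\bC'\in\cO$ close to $M_\tau$, let $u_{\tau,\bC'}$ be the graph function of $M_\tau$ over the copy of $\Omega$ in $\bC'$. Define
\[
E(\tau)=\min_{\bC'}\|u_{\tau,\bC'}\|_{L^2}.
\]
Let $j_i\to\infty$, and pass to a subsequence for which Proposition \ref{prop:blowup} and \eqref{eq:velocity} hold. Write $t_i=t(\lambda_{j_i})$. For $|\tau-j_i|\leq1$ we have $u_{\tau,\bC}/t_i\to\alpha\phi$. Since $\phi$ is orthogonal to the rotation fields, each minimizing $\bC'$ is within $o(t_i)$ of $\bC$. The normal velocity of $M_\tau$ is $\pm(\log2)\,X\cdot\nu$. So, uniformly in $\tau$ and in the minimizer,
\[
u_{\tau,\bC'}/t_i\to\alpha\phi,\qquad\partial_\tau u_{\tau,\bC'}/D_{j_i}\to\pm(\log2)\,\beta\phi.
\]
The function $E$ is locally Lipschitz. Wherever it is differentiable, $E'=\langle u,\partial_\tau u\rangle/\|u\|$, where $u=u_{\tau,\bC'}$ for any minimizer. Hence
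\[
E'(\tau)/D_{j_i}\longrightarrow\pm(\log2)\operatorname{sgn}(\alpha)\,\beta\,\|\phi\|_{L^2(\Omega)},
\]
uniformly for almost every $\tau\in[j_i-1,j_i+1]$.

It follows that for every large $j$, the derivative $E'$ has a constant sign on $[j-1,j+1]$ and satisfies $|E'|\geq cD_j$ there. These intervals overlap, so $E$ is eventually monotone. Since $E$ is bounded, $\sum D_j<\infty$.

To conclude, let $\varphi\in C^1_c(\{\frac12<\rho<1\})$. The first variation formula for $\varphi X$ gives, for $j\leq\tau\leq j+1$,
\[
\Bigl|\frac{d}{d\tau}\int_{M_\tau}\varphi\Bigr|\leq K\int_{M_\tau\cap\operatorname{spt}\varphi}|X\cdot\nu|+K4^{-j}\leq K(D_j+D_{j+1}+4^{-j}).
\]
So $\int_{M_\tau}\varphi$ converges. All tangent cones therefore agree on an annulus, and hence they coincide.
\end{proof}

We turn to $C=C_{1,5}$, with $k$ arbitrary. Here $n=7$, $\gamma=-2$, $m=3$, and $\psi_1$ is constant. For $x=(x',x'')\in\bR^2\times\bR^6$, put $a=|x'|$ and $b=|x''|$, so that $U_\pm=\{\pm(5a^2-b^2)>0\}$. The cone minimizes area on only one side \cite{Lin}. The next lemma expresses this through explicit barriers. The first is modeled on the subcalibrations of \cite{DP,Liu}.

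\begin{lemma}\label{lem:barriers}
\begin{enumerate}[\rm(a)]
\item For $0\leq t\leq1$, let $\Psi_t=a^{3/2}\bigl((5+t)a^2-b^2\bigr)$. Wherever $\Psi_t>0$,
\[
\cH(\Psi_t)\geq c\,r^{-2}(\Psi_t+t\,r^{7/2}),\qquad|\nabla\Psi_t|\geq c\,r^{5/2},\qquad|\nabla^2\Psi_t|\leq Kr^{3/2}.
\]
\item There is a smooth positive function $G$ on $\overline{U}_-\setminus\{0\}$, homogeneous of degree one, with $\cH(G)\leq-c/r$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a function $f(a,b)$,
\begin{equation}\label{eq:H}
|\nabla f|^2\cH(f)=f_{aa}f_b^2-2f_{ab}f_af_b+f_{bb}f_a^2+\Bigl(\frac{f_a}a+\frac{5f_b}b\Bigr)|\nabla f|^2.
\end{equation}
For (a), we may take $a=1$ by homogeneity. Put $e=5+t$ and $w=e-b^2=\Psi_t\in(0,6]$. Then $f=\Psi_t$ has
\[
f_a=2e+\tfrac32w,\quad f_b=-2b,\quad f_{aa}=8e+\tfrac34w,\quad f_{ab}=-3b,\quad f_{bb}=-2.
\]
The right side of \eqref{eq:H} equals
\[
8e(e+1)t+(18e^2-97e+40)\,w+(\tfrac{27}2e-18)\,w^2+\tfrac{27}8w^3\ \geq\ 5(t+w),
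\]
and (a) follows.

For (b), take $\sigma>0$ small. For $b\geq\frac12$, set
\[
Y(b)=b^{-2}-\sigma(b^{-1}-b^{-3}+b^{-6}),\qquad\zeta=\frac Y{b^2},\qquad\xi=-\frac{Y'}{2b},\qquad f=b^2-5a^2-Y(b).
\]
The function $b^3\zeta$ has negative derivative and tends to $-\sigma$. So $\zeta$ decreases from $1$ to $0$, with $\zeta'<0$, on a compact interval $[b_0,b_1]$, where $b_0=1+O(\sigma)$. The hypersurface
\[
\Gamma=\{f=0,\ b_0\leq b\leq b_1\}=\{5a^2/b^2=1-\zeta(b),\ b_0\leq b\leq b_1\}
\]
meets every ray of $\overline U_-$ exactly once, and $x\cdot\nabla f=-b^3\zeta'>0$ on it. Let $G$ be homogeneous of degree one with $G=1$ on $\Gamma$. It suffices to show that $\cH(f)<0$ on $\Gamma$.

By \eqref{eq:H}, we have $|\nabla f|^2\cH(f)=-40b^2Q$ on $\Gamma$, where
\[
Q=(1+\xi)^2(1-\xi)-(1-\zeta)(1+5\xi-\tfrac12Y'').
\]
The part of $Q$ that is linear in $Y$ maps $b^{-l}$ to $\frac12(l-1)(l-2)b^{-l-2}$. Hence
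\[
Q=b^{-8}-b^{-12}+\sigma b^{-5}+O(\sigma b^{-6}),
\]
and this expansion may be differentiated. In particular $Q>0$ for $b\geq b_2$, where $b_2$ does not depend on $\sigma$. At $b_0$ we have $\zeta=1$ and
\[
1-\xi=\zeta-\xi=\sigma\bigl(2b_0^{-8}-\tfrac12b_0^{-3}-\tfrac12b_0^{-5}\bigr)>0,
\]
so $Q(b_0)>0$. The function $b^{-8}-b^{-12}$ has derivative $4$ at $b=1$ and is positive on $(1,b_2]$. Therefore $Q>0$ on $[b_0,b_2]$ as well, once $\sigma$ is small.
\end{proof}

Near the axis we can now control only one side. Accordingly, we redefine
\[
\delta(M)=\min_{q\in SO(8+k)}\ \sup_{(qM)\cap B_1}\max\bigl\{\Psi_0,\ -(r-\tfrac1{16})_+\Psi_0\bigr\}.
\]
Optimal cones and tempered sequences are defined as before, using this distance.

\begin{proposition}\label{prop:15}
For $\bC=C_{1,5}\times\bR^k$ there is no tempered sequence.
\end{proposition}

\begin{proof}
Suppose that $M_i$ is tempered. Put $t_i=\delta(M_i)$ and rotate so that $\bC$ is optimal. The distance controls both sides over $\Omega\cup2\Omega$. So, as before, the optimal cones for $2^lM_i$ are within $O(t_i)$ of $\bC$. Since $\Psi_0$ is locally Lipschitz, we have $\Psi_0\leq O(t_i)$ on bounded subsets of $M_i$. Thus $u_i/t_i$ is bounded above on compact sets off the axis, and it is bounded on $\Omega$. By the Harnack inequality, a subsequence converges to a Jacobi field $u$. Summing the rotation fields as in Proposition \ref{prop:blowup}, we obtain for every $s>0$
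\begin{equation}\label{eq:onesided}
u\leq Kr^{-5/2}s^{7/2}(s^\ve+s^{-\ve})\ \text{ in }B_s,\qquad|u|\leq Ks\,(s^\ve+s^{-\ve})\ \text{ on }s\Omega.
\end{equation}
Off the axis, the restriction of $t_i^{-1}\Psi_{t_i}$ to $M_i$ converges to $a^{3/2}(2\sqrt5\,ru+a^2)$. We write $U=r^2u$.

\emph{Step 1: a barrier.} Fix $y_0\in\bR^k$ and $\sigma\in(0,1)$. Put
\[
T=\{r\leq\sigma,\ |y-y_0|\leq2\sigma\},\qquad F=\Lambda(|y-y_0|-\sigma)_+^4,\qquad\Xi_i=\Psi_{t_i}-t_iF.
\]
Choose $\Lambda$ so large that $\Xi_i<0$ on $M_i\cap T\cap\{|y-y_0|=2\sigma\}$. We claim that points where $\Xi_i$ attains a positive maximum on $M_i\cap T$ cannot approach the axis.

At such a point, $t_iF<\Psi_{t_i}\leq Kr^{7/2}$. By Lemma \ref{lem:barriers}(a), in the Euclidean metric,
\[
|\cH(\Xi_i)-\cH(\Psi_{t_i})|\leq K\bigl(t_i|\nabla^2F|+t_i^2r^{-7/2}|\nabla F|^2\bigr)\leq Kt_iF^{1/2}\leq Kt_ir^{-7/4}(F+r^{7/2}).
\]
Passing to the metric $g_i$ changes $\cH(\Xi_i)$ by $o(t_i)(r^{3/2}+F^{1/2})$. So in that metric
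\[
\cH(\Xi_i)\geq t_ir^{-2}(F+r^{7/2})\bigl(c-Kr^{1/4}-o(1)\bigr).
\]
If $r\to0$, this is positive at an interior maximum, contrary to (M1).

\emph{Step 2: $\limsup_{X\to(0,y_0)}U\geq0$ for every $y_0$.} If not, then for small $\sigma$ the limit of $t_i^{-1}\Psi_{t_i}$ is negative on $T$ off the axis. Step 1 gives $\Xi_i\leq0$ on $M_i\cap T$ for large $i$. Hence
\[
M_i\cap T'\subset\{b^2\geq(5+t_i)a^2\},\qquad\text{where }T'=\{r\leq\sigma,\ |y-y_0|\leq\sigma\}.
\]
Moreover, $M_i$ does not meet the axis in the interior of $T'$. Indeed, a tangent cone at such a point would meet $\bC$ in a non-empty subset of the axis, contrary to (M3).

Now minimize $G(x)+\eta|y-y_0|^2$ over $M_i\cap T'$, where $\eta>0$ is fixed and $G(0)=0$. The minimum tends to zero, since $M_i\to\bC$. So it is attained at an interior point, where $x\in U_-$. There, Lemma \ref{lem:barriers}(b) gives
\[
\cH\bigl(G+\eta|y-y_0|^2\bigr)\leq r^{-1}\bigl(-c+K\eta+o(1)\bigr).
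\]
For small $\eta$ this contradicts (M1), applied to the negative of this function.

\emph{Step 3: $u$ satisfies \eqref{eq:growth}.} By scaling \eqref{eq:onesided}, it suffices to bound $|U|$ in $B_1$, given that $U\leq Kr^{-1/2}$ in $B_8$ and $|U|\leq K$ on $\Omega$. The Jacobi equation reads
\[
U_{rr}+2r^{-1}U_r+r^{-2}\Delta_\Sigma U+\Delta_yU=0.
\]
Regard $r$ as the radius in $\bR^3$. Off the axis of $\bR^3\times\bR^k$, the average $\bar U$ of $U$ over $\Sigma$ is harmonic, and $\max_\Sigma U_+$ is subharmonic. The latter is $O(r^{-1/2})$, so a cutoff argument shows that it is subharmonic across the axis. The mean value inequality gives $U<K_1$ in $B_4$, for some $K_1=K_1(K)$.

By the Harnack inequality at scale $r$, the functions $K_1-U$ and $K_1-\bar U$ are comparable in $B_3$. The second extends to a positive superharmonic function, whose Riesz measure is carried by the axis. If this measure were non-zero, it would have positive lower $k$-dimensional density at some point. Its potential, with kernel $|X|^{-k-1}$, would tend to $+\infty$ there. Then $U\to-\infty$ at that point, contrary to Step 2. So $K_1-\bar U$ is harmonic in $B_3$, and the Harnack inequality bounds it in $B_1$.

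\emph{Step 4: conclusion.} By Lemma \ref{lem:jacobi}, $u=z+r^{-2}P$, where $P(0,\cdot)$ is a homogeneous cubic. Step 2 gives $P(0,\cdot)\geq0$. A cubic is odd, so $P=0$. After a rotation of size $O(t_i)$, we have $u=0$.

Suppose that $\Psi_0(X_i)\geq\eta t_i$ for some $\eta>0$ and some $X_i\in M_i\cap B_1$. Then $X_i$ subconverges to a point $(0,y_0)$. Apply Step 1 with $\sigma^{7/2}<\eta$. The maximum of $\Xi_i$ is at least $\eta t_i$, whereas $\limsup\Xi_i/t_i\leq\sigma^{7/2}$ off the axis. This contradicts Step 1. Therefore $\delta(M_i)=o(t_i)$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:15}]
We use the notation $M_\tau$ and $\cT$ from the proof of Theorem \ref{thm:main}. A tangent cone close to $\cO$ with $\delta=0$ contains an element of $\cO$, by (M2). It has the same density, so it equals that element. Hence cones of $\cT\setminus\cO$ converging to $\cO$ would form a tempered sequence. By Proposition \ref{prop:15} and connectedness, $\cT\subset\cO$.

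Likewise, infinitely many dominant indices for $\delta(M_j)$ would give a tempered sequence. So Lemma \ref{lem:sequence}(a) yields $\delta(M_j)\leq K2^{-\ve j}$. The optimal cones converge at this rate, and their limit is $\bC$. By the Harnack inequality and Schauder estimates, the graph functions of $M_j$ over $\bC$ are $O(2^{-\ve j})$ on compact sets off the axis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The cones $C_{p,q}$ with $p+q\geq6$ other than $C_{1,5}$ are strictly minimizing (see \cite{HS,FTW}) and satisfy (R). The cone $C_{1,5}$ is covered by Theorem \ref{thm:15}.

Let $F$ be Cartan's cubic on $\bR^{3d+2}$, with $d\in\{4,8\}$. It satisfies $\Delta F=0$ and $|\nabla F|^2=9r^4$. Put $C=\{F=0\}$. Then $n=3d+1$, $|A_\Sigma|^2=6d$ and $s_1^2=\frac{n^2}4-9d>0$. Let $f=F/r^3$, $\Xi=r^{n/2}f$ and $Q^2=\frac{n^2}4f^2+9(1-f^2)\geq9$. We compute
\[
r\operatorname{div}\frac{\nabla\Xi}{|\nabla\Xi|}=\frac fQ\Bigl(\frac{n^2}2-9d-\frac{9n^2}{4Q^2}\Bigr),
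\]
and the bracket is at least $s_1^2$. So $C$ is minimizing, by subcalibration \cite{DP}. By (M1), $\Xi$ cannot tend to zero along a Hardt--Simon leaf. This excludes the fast decay $r^{1-n/2-s_1}$, so $C$ is strictly minimizing by \cite[Theorem 3.2]{HS}.

The spectrum of $\Sigma$ was computed by Solomon \cite{So}, and we derive the part that we need. For $\theta_i=\frac\pi6,\frac\pi2,\frac{5\pi}6$, put
\[
p_i=x\cos\theta_i+\nu\sin\theta_i,\qquad q_i=x\sin\theta_i-\nu\cos\theta_i.
\]
The $i$-th curvature foliation of $\Sigma$ consists of totally geodesic $d$-spheres of radius $\sin\theta_i$. Along each of them $p_i$ is constant, and $q_i$ runs over the unit normal sphere of the focal set $\{F=\pm1\}$ at $p_i$. The projection onto that normal space is $\frac13I\mp\frac19\nabla^2F(p_i)+\frac13p_i\otimes p_i$. Hence
\[
-\Delta_\Sigma=4(L_1+L_2+L_3)-3L_2,
\]
where the unit sphere Laplacians $L_i$ act on polynomials of degree $D$ in $(x,\nu)$, modulo lower degree, by
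\[
L_i=E_i(E_i+d-1)-\tfrac13(p_i\cdot\partial_{q_i})^2,\qquad E_i=q_i\cdot\partial_{q_i}.
\]

These operators come from the action of $\mathfrak{gl}_2$ on the pair $(x,\nu)$. Consider an irreducible summand of dimension $l+1$, where $l\leq D$ and $l\equiv D$ mod $2$. Summing over the three frames produces the Casimir operator of $\mathfrak{sl}_2$ and gives $4\sum L_i=3D(D+2d-2)+l(l+2)$. The operator $L_2$ is triangular in an eigenbasis of $E_2$. Since polynomials are dense, every eigenvalue of $-\Delta_\Sigma$ has the form
\[
3(d-1)(2D-j)+3D^2-3j^2+l(l+2),\qquad j\in\bZ,\quad|2j-D|\leq l.
\]
For $D\geq3$ this is at least $9d+6$. The only values up to $9d$ are therefore $0$, $3d$, $6d$, $6d+2$ and $9d$. The value $6d$ arises only from the components of $\nu$, which are the translations. The value $9d$ arises only from the components of $x\wedge\nu$, which are the rotations. The value $6d+2$ gives a degree in $(0,1)$. The value $3d$ gives the degree $\frac12(\sqrt{73}-11)$ if $d=4$, and $\frac12(\sqrt{433}-23)$ if $d=8$. Thus (R) holds, and Theorem \ref{thm:main} applies.
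\end{proof}

\end{document}
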